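\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{claim}{}[section]
\newtheorem{theorem}[claim]{Theorem}
\newtheorem{lemma}[claim]{Lemma}
\newtheorem{proposition}[claim]{Proposition}
\newtheorem{corollary}[claim]{Corollary}
\newtheorem{definition}[claim]{Definition}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Cdb}{\mathbb{C}}
\newcommand{\Fdb}{\mathbb{F}}
\newcommand{\var}[1]{\Vert #1 \Vert_{v}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Monotone and weak sequential limits]
{Monotone and weak sequential limits in C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the monotone sequential closure of a separable C*-algebra
in its second dual equals the weak* sequential closure only if the
algebra is of type I. This settles a problem going back to Davies and
Pedersen. Every other separable C*-algebra contains a sequence which
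converges strongly in all representations, but whose limit cannot be
reached by any transfinite iteration of monotone sequential limits. We
deduce a similar result for open tripotents.
\end{abstract}

\maketitle

\section{Introduction}

Blecher and Werner \cite{BW} classified the natural orderings of a
selfadjoint ternary ring of operators by means of open tripotents, which
are elements of the second dual reached from the original space by an
increasing limit. Their work belongs to a line of thought, due to
Kadison, Akemann and Pedersen, in which the topology and measure theory
of an operator algebra are built out of its order. Here we ask how much
of the second dual the order is able to reach. If nets are allowed then
it reaches everything, since a C*-algebra of operators containing the
limits of its bounded monotone nets is weakly closed \cite{Kad1}. We
answer the corresponding question for sequences.

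Let $A$ be a separable C*-algebra, with second dual $A''$. There are two
classical candidates for the algebra of `bounded Borel functions' over
$A$. The first comes from the order \cite{Kad2,Ped1}. Let $\cB(A)_{sa}$
be the smallest subset of $A''_{sa}$ which contains $A_{sa}$, and
contains the limit of each of its bounded monotone sequences. Its linear
span $\cB(A)$ is Pedersen's {\em enveloping Borel $*$-algebra}. The
second is Davies' {\em $\Sigma^*$-envelope} $\Sigma(A)$, the smallest
subset of $A''$ which contains $A$ and is closed under weak* limits of
sequences \cite{Dav}. More generally, a {\em $\Sigma^*$-algebra} is a
C*-algebra of operators closed under weak operator limits of sequences.

Evidently $\cB(A) \subset \Sigma(A)$. Equality holds if $A$ is
commutative, because a limit is then a $\limsup$. Pedersen proved in 1969
that equality holds if $A$ is of type I \cite{Ped1}. Whether it always
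holds has, to our knowledge, remained open since then; see
\cite[4.5.14]{Ped2}, and also \cite{Bea,SW} for more recent work with
these two classes of algebras. We show that Pedersen's case is the only
one.

\begin{theorem} \label{main}
For a separable C*-algebra $A$, the following are equivalent:
\begin{itemize}
\item [(i)] $A$ is of type I.
\item [(ii)] $\cB(A) = \Sigma(A)$.
\item [(iii)] $\cB(A)$ contains the limit of every sequence in $A_{sa}$
which converges strongly in every representation of $A$.
\item [(iv)] $\cB(A)$ is $*$-isomorphic to some $\Sigma^*$-algebra.
\end{itemize}
If these fail, then $A$ contains a sequence of selfadjoint contractions
which converges strongly in every representation, and whose limit has
distance $1$ from $\cB(A)$.
\end{theorem}

In Section 2 we construct an AF algebra $D$, and a sequence $(x_n)$ in
$D$ whose increments are controlled by a variation norm of the type used
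by James \cite{Jam}. Its limit $x$ is discontinuous on the state space,
because $(x_n)$ may jump at an arbitrarily late time. Our aim is to show
that such jumps can be hidden from any given element of $\cB(D)$. In
Section 3 we introduce the families of matrix states which do the hiding.
Section 4 contains the main step: the jumps can be hidden from one more
monotone limit. In Section 5 we pass from $D$ to all separable algebras
which are not of type I, and in Section 6 we return to open tripotents.

The closest precedent that we know is Blackwell's theorem that no Borel
function on $\{0,1\}^{\mathbb N}$ computes limits in probability
\cite{Bla}. His theorem yields a representation of an algebra of Borel
functions whose range is not sequentially closed. It does not decide our
problem, since the sequence in question diverges at point masses, whereas
ours has to converge at every state. We do borrow from it the idea of
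masking a change by many disturbances of small probability. The
additional ingredient is that in a superposition, unlike in a classical
mixture, such disturbances can be undone at almost no cost. The device of
refining a Polish topology to make Borel functions continuous is standard
(see \cite[Section 13]{Kec}).

Next we fix notation and collect some standard facts. We write $M_d$ for
the $d \times d$ complex matrices, $\Tr$ for the unnormalized trace, and
$\beta''$ for the second adjoint of a map $\beta$. We abbreviate `unital
completely positive' to {\em ucp}. A map from a C*-algebra into $M_d$ is
always identified with its weak* continuous extension to the second dual.

\begin{proposition} \label{facts}
Let $A$ and $C$ be separable C*-algebras. Then:
\begin{itemize}
\item [(1)] $\cB(A)$ and $\Sigma(A)$ are C*-subalgebras of $A''$.
\item [(2)] $\cB(A)$ contains the identity of $A''$, and all open and
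all closed projections.
\item [(3)] If $\beta : A \to C$ is a positive linear map, then
$\beta''(\cB(A)) \subset \cB(C)$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) \ See \cite[Section 4.5]{Ped2} and \cite{Dav}.

(2) \ An open projection is the limit of an increasing approximate
identity for a hereditary subalgebra. By separability this may be taken
to be a sequence.

(3) \ The selfadjoint $h$ with $\beta''(h) \in \cB(C)$ form a set which
contains $A_{sa}$ and is closed under limits of bounded monotone
sequences.
\end{proof}

From descriptive set theory we use three facts (see \cite{Kec}). A
$G_\delta$ subset of a Polish space is Polish. The zero set of a
pointwise limit of a sequence of continuous real functions is a
$G_\delta$. A bounded lower semicontinuous function on a Polish space has
a dense set of points of continuity.

\section{Sequences of bounded variation}

If $y = (y(n))_{n \geq 0}$ is a sequence of operators on a Hilbert space,
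with $y(0) = 0$, we define its {\em variation} by
$$
\var{y} = \sup \Big( \sum_{i=1}^k
\Vert (y(n_i) - y(n_{i-1})) \eta \Vert^4 \Big)^{1/4} .
$$
The supremum is over all unit vectors $\eta$ and all finite lists
$n_0 < n_1 < \cdots < n_k$. Algebraic operations on sequences are
performed termwise. The {\em support} of $y$ is $\{ n : y(n) \neq 0 \}$.

\begin{lemma} \label{varl}
The variation has the following properties.
\begin{itemize}
\item [(1)] It satisfies the triangle inequality. Also
$\Vert y(n) \Vert \leq \var{y}$, and
$\var{a y b} \leq \Vert a \Vert \var{y} \Vert b \Vert$ for operators
$a, b$. If $\var{y} < \infty$ then $(y(n))$ converges strongly.
\item [(2)] $\var{\oplus_j \, y_j} = \sup_j \var{y_j}$. The variation of
a sequence in a C*-algebra is the same in all faithful representations,
and is not increased by completely positive contractions.
\item [(3)] If $f_1, \ldots, f_N$ have disjoint supports, then
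$\var{\sum_j f_j} \leq 2 N^{1/4} \max_j \var{f_j}$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) \ This is clear from the definition.

(2) \ Put $\Delta_i = y(n_i) - y(n_{i-1})$. The expression
$\sum_i \omega(\Delta_i^* \Delta_i)^2$ is a convex, weak* continuous
function of the positive functional $\omega$. Hence its supremum over the
vector states of a direct sum equals its supremum over the vector states
of the summands. For the same reason, its supremum over the vector states
of a faithful representation equals its supremum over all positive
functionals of norm at most $1$. The last assertion now follows from the
Kadison--Schwarz inequality.

(3) \ For given $m$ and $n$, at most two of the operators
$f_j(n) - f_j(m)$ are nonzero. Therefore
$$
\Big\Vert \sum_j (f_j(n) - f_j(m)) \eta \Big\Vert^4 \leq
8 \sum_j \Vert (f_j(n) - f_j(m)) \eta \Vert^4 .
$$
Now sum over the consecutive pairs in a list.
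\end{proof}

\begin{definition} \label{pathd}
A {\em path} of size $d$ is an eventually constant sequence $y$ of
symmetric $d \times d$ matrices with rational entries, such that
$y(0) = 0$. We write $y(\infty)$ for its final value. If $z$ is a
symmetric rational matrix of the same size and $t \geq 1$, we put
$$
y_{z,t} = y + z 1_{[t,\infty)} .
$$
We say that $y_{z,t}$ is obtained from $y$ by a {\em jump} $z$ at time
$t$.
\end{definition}

There are only countably many paths. A real orthogonal matrix with
rational entries will be called a {\em rotation}. Direct sums of paths,
and conjugates of paths by rotations, are again paths.

We now construct the algebra. By a {\em recipe} we mean a tuple
$(k_1, \ldots, k_l ; u, z)$, where $k_1, \ldots, k_l$ are nonnegative
integers, $u$ is a rotation, and $z$ is a symmetric rational matrix of
the same size as $u$. Fix a sequence of recipes in which every recipe
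occurs infinitely often.

We define paths $y_k$, of sizes $d_k$, by recursion. Let $d_0 = 1$ and
$y_0 = 0$. For $k \geq 1$, let $(k_1, \ldots, k_l ; u, z)$ be the $k$th
recipe. Suppose that all $k_i < k$, that $u$ has size
$d_{k_1} + \cdots + d_{k_l}$, and that the path
\begin{equation} \label{yk}
u^* (y_{k_1} \oplus \cdots \oplus y_{k_l}) u + z 1_{[k,\infty)}
\end{equation}
has variation less than $1$. Then we say that this recipe is {\em used at
time} $k$, and we let $y_k$ be the path (\ref{yk}). Otherwise we use the
recipe $(0;1,0)$ at time $k$ in its place, so that $y_k = 0$. In either
case $\var{y_k} < 1$.

For $a = (a_j) \in \prod_j M_{d_j}$ and $k \geq 1$, put
$\rho_k(a) = u^* (a_{k_1} \oplus \cdots \oplus a_{k_l}) u$, where $u$ and
the $k_i$ are taken from the recipe used at time $k$. Define
$$
D_n = \Big\{ a \in \prod_j M_{d_j} : a_k = \rho_k(a) \; \text{ for all }
k > n \Big\} .
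$$
An element of $D_n$ is freely determined by its coordinates
$a_0, \ldots, a_n$. Thus $(D_n)$ is an increasing sequence of finite
dimensional unital C*-subalgebras of the product. Let $D$ be the closure
of their union, and put
$$
x_n = (y_k(n))_{k \geq 0} .
$$
By (\ref{yk}) we have $x_n \in D_n$, and by Lemma \ref{varl} (2) the
sequence $(x_n)$ has variation at most $1$. Hence it converges strongly
in every representation of $D$. We write $x$ for its limit in $D''$,
which is a selfadjoint contraction.

A representation of $D$ is {\em standard} if it has the form
$\pi(a) = u^* (a_{k_1} \oplus \cdots \oplus a_{k_l}) u$ for a rotation
$u$. In this case $(\pi(x_n))$ is a path, which we call the {\em path of}
$\pi$.

\begin{lemma} \label{base}
Let $\pi$ be a standard representation with path $y$, and suppose that
$\var{y_{z,t}} < 1$ for all large $t$. Then there are times
$t_1 < t_2 < \cdots$, and standard representations $\pi_i$ with paths
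$y_{z,t_i}$, such that $\pi_i(a) \to \pi(a)$ for all $a \in D$.
\end{lemma}

\begin{proof}
Consider the recipe made of $z$ and the data defining $\pi$. It is used
at infinitely many times $t$. For such $t$, the representation
$a \mapsto a_t$ has path $y_{z,t}$, and agrees with $\pi$ on $D_{t-1}$.
\end{proof}

\section{Systems of matrix states}

Let $S_d$ be the set of ucp maps from $D$ to $M_d$. For a path $y$ of
size $d$, put
$$
S[y] = \{ \varphi \in S_d : \varphi(x) = y(\infty) \} .
$$
If $\Gamma \subset D''_{sa}$, we write $\tau_\Gamma$ for the weakest
topology on $S_d$ making the maps $\varphi \mapsto \varphi(b)$ continuous
for all $b \in \Gamma$. Direct sums, conjugation by rotations, and
passage to a corner are continuous operations for these topologies. If
$\Gamma$ is countable, then $\tau_\Gamma$ has a countable base of convex
sets.

\begin{definition} \label{admd}
A countable set $\Gamma \subset D''_{sa}$ is {\em admissible} if it
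contains a norm dense subset of $D_{sa}$, and if $(S_d, \tau_\Gamma)$ is
Polish for every $d$.
\end{definition}

\begin{lemma} \label{adml}
Admissible sets have the following properties.
\begin{itemize}
\item [(1)] A countable dense subset of $D_{sa}$ is admissible.
\item [(2)] If $\Gamma$ is admissible, then $(S[y],\tau_\Gamma)$ is
Polish for every path $y$.
\item [(3)] If $\Gamma$ is admissible, and $h$ is the weak* limit of a
sequence in $\Gamma$, then $\Gamma \cup \{ h \}$ is admissible.
\item [(4)] The union of an increasing sequence of admissible sets is
admissible.
\end{itemize}
\end{lemma}

\begin{proof}
(1) \ In this case $S_d$ is compact and metrizable.

(2) \ The set $S[y]$ is the z[e]ro set of the function
$\lim_n \Vert \varphi(x_n) - y(\infty) \Vert$ of $\varphi$, and so it is
a $G_\delta$.

(3) \ Similarly, the graph of $\varphi \mapsto \varphi(h)$ is a
$G_\delta$ in $(S_d,\tau_\Gamma) \times M_d$. This graph is homeomorphic
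to $(S_d, \tau_{\Gamma \cup \{h\}})$.

(4) \ With the new topology, $S_d$ is the diagonal in a countable product
of Polish spaces. The diagonal is closed, since each of these topologies
refines the Hausdorff topology in (1).
\end{proof}

\begin{definition} \label{sysd}
Let $\Gamma$ be admissible, and let $0 < \lambda \leq 1$. A
{\em $\Gamma$-system of width} $\lambda$ assigns to each path $y$ with
$\var{y} < \lambda$ a possibly empty set $\cG(y) \subset S[y]$, in such a
way that:
\begin{itemize}
\item [(a)] If $\varphi \in \cG(y)$, $\psi \in \cG(w)$, and $u$ is a
rotation of the same size as $y$, then
$\varphi \oplus \psi \in \cG(y \oplus w)$ and
$u^* \varphi u \in \cG(u^* y u)$.
\item [(b)] If $U$ is a $\tau_\Gamma$-open set meeting $\cG(y)$, and if
$\var{y_{z,t}} < \lambda$ for all large $t$, then $U$ meets
$\cG(y_{z,t})$ for arbitrarily large $t$.
\end{itemize}
We say that a $\Gamma_1$-system $\cG_1$ of width $\mu \leq \lambda$
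{\em refines} $\cG$ if $\Gamma \subset \Gamma_1$, and if $\cG(y)$ is
contained in the $\tau_\Gamma$-closure of $\cG_1(y)$ whenever
$\var{y} < \mu$.
\end{definition}

Condition (b) says that a late jump changes the value at $x$ by $z$, but
can be hidden from $\Gamma$. Refinement is transitive. A system is
refined by its restriction to any smaller width. Note that we do not ask
for $\cG_1(y)$ to be a subset of $\cG(y)$.

\medskip

{\bf Example.} Let $\Gamma_0$ be a countable dense subset of $D_{sa}$,
and let $\cG_0(y)$ be the set of standard representations with path $y$.
By Lemma \ref{base}, $\cG_0$ is a $\Gamma_0$-system of width $1$. For the
zero path of size $1$, the set $\cG_0(0)$ contains the character
$a \mapsto a_0$. Hence $\cG(0) \neq \emptyset$ for every refinement $\cG$
of $\cG_0$.

\medskip

The next lemma is an application of the Mittag-Leffler argument.

\begin{lemma} \label{liml}
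For $k \geq 1$, let $\cG_k$ be a $\Gamma_k$-system of width at least
$\mu > 0$. Suppose that $\cG_{k+1}$ refines $\cG_k$ for each $k$, and put
$\Gamma = \cup_k \, \Gamma_k$. Then there is a $\Gamma$-system of width
$\mu$ which refines every $\cG_k$.
\end{lemma}

\begin{proof}
Write $\tau_k$ for $\tau_{\Gamma_k}$. For $\var{y} < \mu$, let $\cG(y)$
be the set of $\varphi \in S[y]$ such that each
$\tau_\Gamma$-neighborhood of $\varphi$ meets $\cG_k(y)$ for all large
$k$. Condition (a) follows from the continuity of the two operations.

Claim: $\cG_k(y)$ lies in the $\tau_k$-closure of $\cG(y)$. For each $i$
choose a complete metric $\delta_i$ for $(S[y],\tau_i)$. Let
$\varphi_k \in \cG_k(y)$ and $\epsilon > 0$. Since $\cG_{j+1}$ refines
$\cG_j$, and $\tau_j$ is finer than $\tau_i$ for $i \leq j$, we may
choose successively $\varphi_{j+1} \in \cG_{j+1}(y)$ with
$$
\delta_i(\varphi_j, \varphi_{j+1}) < 2^{-j} \epsilon, \qquad
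i \leq j, \; \; j \geq k .
$$
This sequence converges in $S[y]$ for each $\tau_i$, necessarily always
to the same map $\varphi$. Hence it converges to $\varphi$ for
$\tau_\Gamma$, so that $\varphi \in \cG(y)$. Also
$\delta_k(\varphi_k,\varphi) \leq \epsilon$. This proves the claim.

To check (b), let $U$ be a $\tau_\Gamma$-open set meeting $\cG(y)$. After
shrinking $U$ we may assume that it is $\tau_k$-open for all large $k$.
Choose such a $k$ for which $U$ meets $\cG_k(y)$. By (b) for $\cG_k$, the
set $U$ meets $\cG_k(y_{z,t})$ for arbitrarily large $t$. By the claim,
it meets $\cG(y_{z,t})$ for the same $t$.
\end{proof}

\section{Monotone limits}

Until the end of the proof of Proposition \ref{succ} we fix a
$\Gamma$-system $\cG$ of width $\lambda$, and a number
$\mu \in (0,\lambda)$. We also fix a bounded increasing sequence $(h_k)$
in $\Gamma$, with limit $h$. Topological terms refer to $\tau_\Gamma$
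unless we say otherwise. The function
$$
\ell(\varphi) = \Tr \varphi(h) = \sup_k \Tr \varphi(h_k)
$$
is bounded, affine and lower semicontinuous on each $S_d$.

We first enlarge the sets $\cG(y)$, by allowing corners and small errors.

\begin{definition} \label{Ld}
Let $y$ be a path of size $d$ with $\var{y} < \mu$. Let
$0 < c < \lambda - \mu$, and let $n \in \{ 0, 1, \ldots, \infty \}$. We
define $L(y,n,c)$ to be the set of upper left $d \times d$ corners of
maps in $\cG(w + e)$, where $w$ and $e$ range over the paths of any
common size at least $d$ such that:
\begin{itemize}
\item [(1)] $\var{w} < \mu$, and $w(m)$ is block diagonal with upper left
block $y(m)$ for all integers $m \leq n$;
\item [(2)] $\var{e} < c$ and $e(\infty) = 0$.
\end{itemize}
We write $L(y,c)$ for $L(y,\infty,c)$.
\end{definition}

The sets $L(y,n,c)$ decrease with $n$ and increase with $c$. When
$n = \infty$, condition (1) says that $w = y \oplus g$ for a path $g$,
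possibly of size $0$. It follows that
$$
\cG(y) \subset L(y,c) \subset S[y] .
$$

\begin{lemma} \label{Ll}
Suppose that $y$ and $y'$ have variation less than $\mu$.
\begin{itemize}
\item [(1)] The sets $L(y,c)$ satisfy {\rm (a)} and {\rm (b)} of
Definition {\rm \ref{sysd}}, with $\mu$ in place of $\lambda$.
\item [(2)] Conjugation by a rotation $u$ takes $L(y,n,c)$ onto
$L(u^* y u,n,c)$.
\item [(3)] The two diagonal corners of a map in $L(y \oplus y',n,c)$ lie
in $L(y,n,c)$ and $L(y',n,c)$ respectively.
\item [(4)] If $t > n$ and $\var{y_{z,t}} < \mu$, then
$L(y_{z,t},c) \subset L(y,n,c)$.
\end{itemize}
\end{lemma}

\begin{proof}
Items (2) and (3), and condition (a) in (1), follow from (a) for $\cG$
and Lemma \ref{varl}. Here we use permutation matrices to reorder the
blocks. Item (4) is clear, since $y$ and $y_{z,t}$ agree up to time $n$.

For condition (b), let $\varphi \in L(y,c)$ be the corner of
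$\Phi \in \cG((y \oplus g) + e)$. A jump $z \oplus 0$ at a large time $t$
produces the path $(y_{z,t} \oplus g) + e$, whose variation is less than
$\mu + c < \lambda$. Apply (b) for $\cG$ at $\Phi$, and take corners.
\end{proof}

For an open set $U \subset S_d$, and a path $y$ of size $d$ with
$\var{y} < \mu$, define
\begin{align*}
P(U,y,c) & = \sup \{ \ell(\varphi) : \varphi \in U \cap L(y,c) \} , \\
Q(U,y,c) & = \inf_{n < \infty} \,
\sup \{ \ell(\chi) : \chi \in U \cap L(y,n,c) \} ,
\end{align*}
where $\sup \emptyset = - \infty$. Thus $Q$ measures how large $\ell$ can
be made with the help of late jumps, and $P$ measures how large it can be
made without them. The following is the key point of the paper.

\begin{lemma} \label{mix}
Suppose that $U$ is convex and open, and that it meets $L(y,c)$. If
$c < c' < \lambda - \mu$, then $Q(U,y,c) \leq P(U,y,c')$.
\end{lemma}

\begin{proof}
Fix a real number $T < Q(U,y,c)$, and a map $\varphi_0 \in U \cap L(y,c)$.
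Choose $s \in (0,1)$ such that both $s$ and $r = \sqrt{1 - s^2}$ are
rational, and let $N$ be the integer part of $s^{-3}$. Such $s$ may be
taken arbitrarily small. As $s \to 0$ we have
\begin{equation} \label{scal}
s N^{1/4} \to 0 \qquad \text{and} \qquad (1 - s^2)^N \to 0 .
\end{equation}
In particular we may assume that $c + 16 s N^{1/4} < c'$.

For $0 \leq j \leq N$ we will construct a map
$$
\Phi_j \in \cG \big( (y \oplus g_j) + e_j + f_{j,1} + \cdots + f_{j,j}
\big)
$$
whose upper left $d \times d$ corner $\varphi_j$ lies in $U$. The paths
here will satisfy $\var{g_j} < \mu$, $\var{e_j} < c$ and
$e_j(\infty) = 0$. The paths $f_{j,1}, \ldots, f_{j,j}$ will have
disjoint finite supports, and variation at most $8s$ each. By Lemma
\ref{varl} (3), any such family satisfies
\begin{equation} \label{err}
\var{e_j + f_{j,1} + \cdots + f_{j,j}} < c + 16 s N^{1/4} < c' .
\end{equation}
Hence $\varphi_j \in L(y,c')$. We will also arrange that
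\begin{equation} \label{gain}
\ell(\varphi_{j+1}) > (1 - s^2) \, \ell(\varphi_j) + s^2 \, T, \qquad
j < N .
\end{equation}

The map $\Phi_0$ is supplied by the definition of $L(y,c)$. Suppose that
$\Phi_j$ has been constructed, acting on $\Cdb^d \oplus G$, and that
$j < N$. Choose an integer $n$ beyond the supports of
$f_{j,1}, \ldots, f_{j,j}$. There exists $\chi \in U \cap L(y,n,c)$ with
$\ell(\chi) > T$. This $\chi$ is the corner of a map
$\Psi \in \cG(w + e)$, acting on $\Cdb^d \oplus G'$ say, where $w$ and
$e$ are as in Definition \ref{Ld}. On
$\Cdb^d \oplus G \oplus \Cdb^d \oplus G'$ consider the path
$W = y \oplus g_j \oplus w$, and the rotation
$$
R(\xi, \gamma, \xi', \gamma') =
(r \xi - s \xi', \, \gamma, \, s \xi + r \xi', \, \gamma') .
$$
We have $\Vert R - 1 \Vert \leq 2s$ and $\var{W} < \mu < 1$. By Lemma
\ref{varl} (1), the path $f = R^* W R - W$ has variation at most $4s$.
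For $m \leq n$, both copies of $\Cdb^d$ reduce $W(m)$, and $W(m)$ acts on
each of them as $y(m)$. Thus $R$ commutes with $W(m)$, and so $f(m) = 0$
for $m \leq n$.

Put
$$
g_{j+1} = g_j \oplus w, \qquad e_{j+1} = R^* (e_j \oplus e) R, \qquad
f_{j+1,i} = R^* (f_{j,i} \oplus 0) R \; \; \; (i \leq j) .
$$
These paths have the required properties. In particular
$\var{e_{j+1}} < c$, because the variation of a direct sum is a maximum.
By condition (a), the map $\Phi = R^* (\Phi_j \oplus \Psi) R$ lies in
$\cG(Y)$, where
$$
Y = (y \oplus g_{j+1}) + e_{j+1} + f_{j+1,1} + \cdots + f_{j+1,j} + f .
$$
The upper left corner of $\Phi$ is $(1 - s^2) \varphi_j + s^2 \chi$. This
belongs to $U$ by convexity, and its value under $\ell$ exceeds the right
side of (\ref{gain}). Since $\ell$ is lower semicontinuous, the corner of
every map in some neighborhood of $\Phi$ has these two properties too.

We now cancel the final value of $f$ by a jump $z = - f(\infty)$. For
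large $t$, the path $Y_{z,t}$ is obtained from $Y$ by replacing $f$ with
$$
f - f(\infty) 1_{[t,\infty)} = f 1_{[0,t)} .
$$
The latter has finite support lying beyond $n$, and variation at most
$2 \var{f} \leq 8s$. By (\ref{err}), with $j+1$ in place of $j$, we
obtain $\var{Y_{z,t}} < \mu + c' < \lambda$. Hence condition (b) provides
a large $t$, and a map $\Phi_{j+1} \in \cG(Y_{z,t})$ in the neighborhood
just described. Setting $f_{j+1,j+1} = f 1_{[0,t)}$ completes the
induction.

Finally, (\ref{gain}) gives
$$
P(U,y,c') \geq \ell(\varphi_N) \geq
T + (1 - s^2)^N (\ell(\varphi_0) - T) .
$$
Letting $s \to 0$ and using (\ref{scal}), we conclude that
$P(U,y,c') \geq T$.
\end{proof}

\begin{proposition} \label{succ}
There is a $(\Gamma \cup \{ h \})$-system of width $\mu$ which refines
$\cG$.
\end{proposition}

\begin{proof}
The set $\Gamma \cup \{ h \}$ is admissible by Lemma \ref{adml} (3). For
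each $d$, fix a countable base of convex open subsets of $S_d$. As $U$
ranges over these bases and $y$ over the paths, we obtain countably many
nondecreasing functions $c \mapsto Q(U,y,c)$, with values in
$[-\infty,\infty)$. Fix $c \in (0, \lambda - \mu)$ at which all of them
are left continuous. If a basic set $U$ meets $L(y,c)$, then it meets
$L(y,c_1)$ for all $c_1 < c$ sufficiently near $c$, because the
inequality in Definition \ref{Ld} (2) is strict. By Lemma \ref{mix} we
have $Q(U,y,c_1) \leq P(U,y,c)$ for these $c_1$. Therefore
\begin{equation} \label{QP}
Q(U,y,c) \leq P(U,y,c) \quad \text{ if } U \text{ is basic and meets }
L(y,c) .
\end{equation}

For $\var{y} < \mu$, let $K(y)$ be the closure of $L(y,c)$ in $S[y]$.
This is a Polish space. We define $\cG_1(y)$ to be the set of
$\varphi \in K(y)$ with the following property: for every $\delta > 0$
there are a neighborhood $U$ of $\varphi$, and an integer $n$, such that
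\begin{equation} \label{sat}
\ell(\chi) < \ell(\varphi) + \delta, \qquad \chi \in U \cap L(y,n,c) .
\end{equation}

Claim: $\cG_1(y)$ is dense in $K(y)$. Since $\ell$ is lower
semicontinuous, it suffices to show that $\cG_1(y)$ contains each point
$\varphi$ at which the restriction of $\ell$ to $K(y)$ is continuous.
Given $\delta > 0$, choose a basic neighborhood $U$ of $\varphi$ with
$\ell < \ell(\varphi) + \delta/2$ on $U \cap K(y)$. This $U$ meets
$L(y,c)$, and so (\ref{QP}) gives
$Q(U,y,c) \leq \ell(\varphi) + \delta/2$. Thus (\ref{sat}) holds for some
$n$, and the claim is proved. As $\cG(y) \subset K(y)$, it follows that
$\cG(y)$ lies in the closure of $\cG_1(y)$. It remains to show that
$\cG_1$ is a $(\Gamma \cup \{ h \})$-system.

(a) \ By Lemma \ref{Ll} (1), the sets $K(y)$ are stable under direct sums
and conjugation by rotations. Property (\ref{sat}) is preserved by such
conjugation, by Lemma \ref{Ll} (2). It is preserved by direct sums by
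Lemma \ref{Ll} (3), since $\ell(\chi)$ is the sum of the values of $\ell$
on the two diagonal corners of $\chi$.

(b) \ Let $\varphi \in \cG_1(y)$, where $y$ has size $d$, and suppose
that $\var{y_{z,t}} < \mu$ for all large $t$. Let $U$ be an open
neighborhood of $\varphi$, and let $\delta > 0$. Choose $k$ with
$\varphi(h - h_k) \leq \delta 1$. By shrinking $U$, we may assume that
(\ref{sat}) holds for some $n$, and that
\begin{equation} \label{low}
\psi(h) \geq \psi(h_k) \geq \varphi(h) - 2 \delta 1, \qquad \psi \in U .
\end{equation}
The set $U$ meets $L(y,c)$. By Lemma \ref{Ll} (1), it meets
$L(y_{z,t},c)$ for arbitrarily large $t > n$. For such $t$, the claim
provides a map $\psi \in U \cap \cG_1(y_{z,t})$. This $\psi$ is a limit
of maps in $U \cap L(y_{z,t},c)$, and these lie in $L(y,n,c)$ by Lemma
\ref{Ll} (4). From (\ref{sat}) and lower semicontinuity we deduce that
$\ell(\psi) \leq \ell(\varphi) + \delta$. By (\ref{low}), the matrix
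$\psi(h) - \varphi(h) + 2 \delta 1$ is positive, and we have just seen
that its trace is at most $(2d+1) \delta$. Hence
$$
\Vert \psi(h) - \varphi(h) \Vert \leq (2d+1) \delta .
$$
Since $U$ and $\delta$ were arbitrary, every
$\tau_{\Gamma \cup \{h\}}$-neighborhood of $\varphi$ meets
$\cG_1(y_{z,t})$ for arbitrarily large $t$.
\end{proof}

\begin{theorem} \label{afth}
The element $x \in \Sigma(D)$ has distance $1$ from $\cB(D)$.
\end{theorem}

\begin{proof}
Let ${\mathcal M}$ be the set of $h \in D''_{sa}$ with the following
property. For every system $\cG$, and every positive $\mu$ smaller than
its width, $\cG$ is refined by a $\Gamma_1$-system of width $\mu$, for
some admissible $\Gamma_1$ containing $h$. Adjoining to an admissible set
an element of $D_{sa}$, or the negative of one of its members, does not
change the topology. Hence $D_{sa} \subset {\mathcal M}$, and
${\mathcal M} = - {\mathcal M}$.

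Suppose that $(h_k)$ is a bounded increasing sequence in ${\mathcal M}$,
with limit $h$. Let $\cG$ have width $\lambda > \mu$, and choose numbers
$$
\lambda > \lambda_1 > \lambda_2 > \cdots > \mu' > \mu .
$$
Starting from $\cG$ we may find successive refinements, the $k$th of
which has width $\lambda_k$, and has $h_k$ in its admissible set. By
Lemma \ref{liml} they have a common refinement of width $\mu'$, whose
admissible set contains every $h_k$. Applying Proposition \ref{succ} to
this system shows that $h \in {\mathcal M}$. Taking negatives, we see
that ${\mathcal M}$ is also closed under limits of bounded decreasing
sequences. Therefore $\cB(D)_{sa} \subset {\mathcal M}$.

Now let $h \in \cB(D)_{sa}$, and let $0 < z < \mu < 1$ with $z$ rational.
There is a $\Gamma$-system $\cG$ of width $\mu$ which refines the system
$\cG_0$ of Section 3, with $h \in \Gamma$. Choose a state
$\varphi \in \cG(0)$. The scalar paths $\pm z 1_{[t,\infty)}$ have
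variation $z$. By condition (b), there are states $\psi_+$ and $\psi_-$
with $\psi_\pm(x) = \pm z$, and with $\psi_\pm(h)$ as close as we please
to $\varphi(h)$. It follows that $\Vert x - h \Vert \geq z$. Letting
$z \to 1$ gives $\Vert x - h \Vert \geq 1$. Since $x$ is a selfadjoint
contraction, the result follows.
\end{proof}

{\bf Remarks.} 1) \ Monotonicity is what makes Lemma \ref{mix} work. The
correcting jumps return $\varphi_j(x)$ to $y(\infty)$, but by lower
semicontinuity they can be made without any appreciable loss in
$\varphi_j(h)$. Noncommutativity enters through the rotation $R$, which
lets us give $\chi$ the weight $s^2$ at the cost of an error of size
$O(s)$.

2) \ The exponent $4$ in the definition of the variation could be
replaced by any $p > 2$. All that is needed in (\ref{scal}) is that
$N s^2 \to \infty$ while $N s^p \to 0$.

\section{C*-algebras which are not of type I}

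Write $\Fdb$ for the CAR algebra. The following lemma is a special case
of a result of Kirchberg on nuclear C*-algebras \cite{Kir}. In our
situation there is a short direct proof.

\begin{lemma} \label{retr}
There are ucp maps $\alpha : D \to \Fdb$ and $\beta : \Fdb \to D$ with
$\beta \circ \alpha = {\rm Id}_D$.
\end{lemma}

\begin{proof}
We construct an increasing sequence of full matrix algebras $F_n$, with
sizes powers of $2$. We also construct ucp maps $\alpha_n : D_n \to F_n$
and $\beta_n : F_n \to D_n$, each extending the previous one, such that
$\beta_n \circ \alpha_n = {\rm Id}$. Begin with $F_0 = D_0 = \Cdb$.

Given the $n$th stage, represent $D_{n+1}$ faithfully and unitally on a
finite dimensional Hilbert space $H$. Choose conditional expectations
$E : B(H) \to D_{n+1}$ and $E' : D_{n+1} \to D_n$. By Stinespring's
theorem, $\beta_n(a) = V^* (a \otimes 1) V$ for an isometry $V$, where
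$a \otimes 1 \in F_n \otimes M_{2^l}$ for some $l \geq 1$. Put
$F_{n+1} = F_n \otimes M_{2^l}$ and $q = 1 - V V^*$, and define
$$
\beta_{n+1}(a) = E(V^* a V), \qquad
\alpha_{n+1}(b) = V b V^* + q \, (\alpha_n(E'(b)) \otimes 1) \, q .
$$
These maps are ucp, $\beta_{n+1}$ extends $\beta_n$, and
$\beta_{n+1} \circ \alpha_{n+1} = {\rm Id}$. If $b \in D_n$ is unitary,
then the contraction $\alpha_n(b) \otimes 1$ is compressed by $V$ to the
unitary $b$. Hence it commutes with $V V^*$, and so
$\alpha_{n+1}(b) = \alpha_n(b) \otimes 1$. Thus $\alpha_{n+1}$ extends
$\alpha_n$. The inductive limit of the $F_n$ is $\Fdb$, and we extend the
maps by continuity.
\end{proof}

\begin{proposition} \label{nonI}
Let $A$ be a separable C*-algebra which is not of type I. Then there is a
sequence of selfadjoint elements $a_n \in A$ with variation at most $1$,
whose limit $a \in A''$ has distance $1$ from $\cB(A)$.
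\end{proposition}

\begin{proof}
We use Glimm's theorem \cite{Gli}, in the form given in
\cite[Theorem 6.7.3]{Ped2}. It provides a C*-subalgebra $C$ of $A$, and a
projection $q \in A''$ commuting with $C$, such that
$q A q = q C \cong \Fdb$. Thus compression by $q$ is a completely
positive contraction $A \to \Fdb$, whose restriction to $C$ is a
surjective $*$-homomorphism. Since $\Fdb$ is separable and nuclear, this
$*$-homomorphism has a completely positive contractive right inverse, by
the Choi--Effros lifting theorem \cite{CE}. Composing with the maps of
Lemma \ref{retr}, we obtain completely positive contractions
$\alpha : D \to A$ and $\beta : A \to D$ with
$\beta \circ \alpha = {\rm Id}_D$.

Put $a_n = \alpha(x_n)$. By Lemma \ref{varl} (2) this sequence has
variation at most $1$. Its limit is $a = \alpha''(x)$, and
$\beta''(a) = x$. If $b \in \cB(A)$, then $\beta''(b) \in \cB(D)$ by
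Proposition \ref{facts} (3). Hence Theorem \ref{afth} gives
$$
\Vert a - b \Vert \geq \Vert x - \beta''(b) \Vert \geq 1 .
$$
Since $\Vert a \Vert \leq 1$, the distance is exactly $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
That (i) implies (ii) is Pedersen's theorem \cite{Ped1}. Clearly (ii)
implies (iii), and (ii) implies (iv) by means of the universal
representation. Proposition \ref{nonI} and Lemma \ref{varl} (1) show that
(iii) implies (i), and they also give the last assertion of the theorem.

(iv) $\Rightarrow$ (ii) \ Let $\theta$ be a $*$-isomorphism from $\cB(A)$
onto a $\Sigma^*$-algebra in $B(H)$. Suppose that $h_k$ increases to $h$
in $\cB(A)$. The strong limit of $(\theta(h_k))$ is $\theta(b)$ for some
$b \in \cB(A)$. Then $h_k \leq b \leq h$ for all $k$, so that $b = h$.
Thus $\theta$ preserves limits of bounded monotone sequences. It
therefore agrees on $\cB(A)$ with the normal representation
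$\bar{\theta}$ of $A''$ extending $\theta_{\vert A}$.

Let $a$ be the weak* limit of a sequence in $\cB(A)$. By hypothesis,
$\bar{\theta}(a) = \theta(b)$ for some $b \in \cB(A)$. Let $\omega$ be a
pure state of $A$. Its support projection $p$ is minimal and closed, and
so $p \in \cB(A)$. Hence $\bar{\theta}(p) = \theta(p) \neq 0$. Applying
$\bar{\theta}$ to the identity $p (a - b) p = \omega(a - b) p$, we see
that $\omega(a - b) = 0$. By dominated convergence, every element of
$\Sigma(A)$ is a Borel function on the quasi-state space of $A$ which
satisfies the barycenter formula. That space is compact and metrizable,
and its nonzero extreme points are the pure states. Choquet's theorem now
gives $a = b$. Thus $\cB(A)$ is weak* sequentially closed.
\end{proof}

In a commutative C*-algebra, the limit of a convergent sequence of
projections can be written using countable unions and intersections. For
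the CAR algebra there is no substitute for this formula.

\begin{corollary} \label{proj}
There is a sequence of projections in $\Fdb$ which converges strongly in
every representation, and whose limit is a projection not belonging to
$\cB(\Fdb)$.
\end{corollary}

\begin{proof}
Take $a_n$ and $a$ as in Proposition \ref{nonI}, with $A = \Fdb$. The
projections
$$
\frac{1}{2} \begin{pmatrix} 1 + a_n & (1 - a_n^2)^{1/2} \\
(1 - a_n^2)^{1/2} & 1 - a_n \end{pmatrix} \in M_2(\Fdb) \cong \Fdb
$$
converge strongly in every representation. The upper left entry of their
limit is $(1 + a)/2$, which is not in $\cB(\Fdb)$. Now apply Proposition
\ref{facts} (3).
\end{proof}

\section{Open tripotents}

Let $Z$ be a separable {\em ternary ring of operators} (TRO), that is, a
separable closed subspace of a C*-algebra with $Z Z^* Z \subset Z$. We
regard $Z$ as the upper right corner of its linking C*-algebra
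${\mathcal L}$, whose diagonal corners are the C*-algebras $Z Z^*$ and
$Z^* Z$. A {\em tripotent} in $Z''$ is an element with $u u^* u = u$, and
tripotents are ordered by $u \leq v$ if $u v^* u = u$. To a tripotent $u$
there corresponds the projection
$$
\hat{u} = \frac{1}{2} \begin{pmatrix} u u^* & u \\ u^* & u^* u
\end{pmatrix} \in {\mathcal L}'' .
$$
Blecher and Neal showed that $u \leq v$ if and only if
$\hat{u} \leq \hat{v}$, and that $u$ is an open tripotent if and only if
$\hat{u}$ is an open projection \cite[Section 2]{BN}. The open tripotents
parametrize the natural cones on $Z$ \cite{BW,BN}.

Put $\cB(Z) = Z'' \cap \cB({\mathcal L})$, and let $\Sigma(Z)$ be the
smallest weak* sequentially closed subset of $Z''$ containing $Z$. The
two diagonal projections of the linking algebra are open. Hence $\cB(Z)$
and $\Sigma(Z)$ are the upper right corners of $\cB({\mathcal L})$ and
$\Sigma({\mathcal L})$, and $\cB(Z) \subset \Sigma(Z)$. By the facts just
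quoted, $\cB(Z)$ is a TRO which contains all open tripotents, and which
is closed under limits of monotone sequences of tripotents. It therefore
contains everything that can be built from the open tripotents by means
of ternary algebra and such limits.

\begin{corollary} \label{tro}
For a separable TRO $Z$, the following are equivalent:
\begin{itemize}
\item [(i)] $Z^* Z$ is of type I.
\item [(ii)] $\cB(Z) = \Sigma(Z)$.
\item [(iii)] Every tripotent in $\Sigma(Z)$ belongs to $\cB(Z)$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) $\Rightarrow$ (ii) \ The algebra ${\mathcal L}$ is Morita equivalent
to $Z^* Z$, and so is of type I. Apply Theorem \ref{main} and take
corners.

(ii) $\Leftrightarrow$ (iii) \ One direction is trivial. For the other,
let $z = v |z|$ be the polar decomposition of an element of $\Sigma(Z)$.
For $t > 0$, the tripotent $v 1_{(t,\infty)}(|z|)$ is a weak* limit of a
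sequence of elements $z f(|z|)$ with $f$ continuous, and so it lies in
$\Sigma(Z)$. Moreover $z$ is a norm limit of linear combinations of these
tripotents.

(ii) $\Rightarrow$ (i) \ Let $A = Z^* Z$, and let $a \in \Sigma(A)$ be
positive. For $z \in Z$ we have $z a \in \Sigma(Z) = \cB(Z)$. Hence
$a w^* z a \in \cB({\mathcal L})$ for all $w, z \in Z$, and so
$a A a \subset \cB({\mathcal L})$. Using an increasing sequential
approximate identity for $A$, we obtain $a^2 \in \cB({\mathcal L})$, and
therefore $a \in \cB({\mathcal L})$. Compressing to the lower right
corner gives $a \in \cB(A)$, by Proposition \ref{facts} (3). Thus
$\cB(A) = \Sigma(A)$, and Theorem \ref{main} applies.
\end{proof}

{\bf Remark.} Suppose that $Z$ is a separable selfadjoint TRO with a
natural ordering. The span $J(Z)$ of its positive cone is a C*-algebra,
and the canonical cone of $Z''$ is the positive cone of $J(Z)''$
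\cite[Sections 3 and 4]{BW}. By Theorem \ref{main}, monotone sequential
limits for this ordering generate the full weak* sequential closure of
$J(Z)$ precisely when $J(Z)$ is of type I.

\end{document}
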